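# Universality of the Benjamini–Hochberg Procedure for Multiple Outcomes with Arbitrary Dependence

Claude

*Autonomous unpublished manuscript*

## Abstract

Genomic studies estimate thousands of causal effects from a few hundred subjects and usually report discoveries with the Benjamini–Hochberg (BH) procedure. The theory of BH under strong correlation largely assumes exactly Gaussian statistics, whereas high-dimensional central limit theorems mainly cover maxima and rectangles. In this paper, we connect the two. Consider $p$ asymptotically linear statistics computed from $n$ observations, with arbitrary effects and arbitrary, possibly singular, correlations. If $\log p\le n^{1/3-c}$ for some $c>0$, they can be coupled with a Gaussian vector on which two-sided BH behaves in the same way. The cutoff and the power agree at every nominal level, up to a vanishing shift of the level. The false discovery proportions agree outside a set of levels of vanishing measure. The exponent $1/3$ is optimal, and exceptional levels already occur for $p\asymp\sqrt n$. The proof combines a dimension-free Gaussian approximation with relative error and a new bound on the oscillations of Gaussian exceedance counts. As a result, Gaussian guarantees for BH carry over to doubly robust estimators of exponentially many treatment effects.

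## 1 Introduction

Causal analyses of single-cell data produce one test statistic per gene, and shared biology makes these statistics strongly dependent. Du et al. (2024) derive doubly robust estimators of standardized and quantile treatment effects in this setting. They approximate the maximal statistic by a Gaussian maximum and control false discoveries by augmenting a family-wise procedure. This is valid, but it returns at most a fixed multiple of the family-wise discoveries. The field's default is the more powerful procedure of Benjamini and Hochberg (1995), which failed to control its error rate in their simulations. What BH does on such statistics has not been characterized.

For Gaussian statistics, much is known. BH controls the false discovery rate (FDR) for one-sided tests with nonnegative correlations (Benjamini and Yekutieli, 2001). It can exceed its nominal level for two-sided tests (Dobriban, 2026; Lei, 2026), though only by a dimension-free factor (Wei, 2026). For estimated effects with $p\gg n$, the sharp results require weak dependence. Liu and Shao (2014) prove validity in that case for $\log p=o(n^{1/3})$, and ask when BH fails as the correlation becomes strong.

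One obstacle to using the Gaussian theory is that the vector of statistics need not be close to Gaussian. Suppose each observation is a random signed row of a $p\times p$ Hadamard matrix. Then the sample mean lies in the span of at most $n$ rows, while its Gaussian counterpart spreads over all $p$ directions.

A second obstacle is that the false discovery proportion (FDP) is a ratio of two counts at a data-dependent cutoff. An arbitrarily small perturbation can move this cutoff by many orders of magnitude. Under strong dependence, neither count concentrates.

We overcome both obstacles and prove a universality theorem. For $\log p\le n^{1/3-c}$, the cutoff, power and FDP of BH depend asymptotically only on the standardized effects and their correlation matrix. Strong dependence therefore costs nothing in the exponent of Liu and Shao, and their question reduces to the Gaussian one at almost every level. We also show that the exceptional levels cannot be removed.

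**Organization.** Section 2 gives a Gaussian approximation with relative error. Section 3 sets up the testing problem. Section 4 states the universality theorem and its sharpness, and Section 5 draws consequences for error control. Related work is reviewed in Appendix A, and proofs are in Appendices B–E.

**Notation.** We write $[p]=\{1,\dots,p\}$, and $\phi$ and $\bar\Phi$ for the standard normal density and survival function. The largest absolute entry of a matrix is $\|\cdot\|_{\max}$. For smooth $F$, $\|D^kF\|_1=\sum_{j_1,\dots,j_k}|\partial_{j_1}\cdots\partial_{j_k}F|$. The constant $C$ may change between lines and is absolute unless stated otherwise.

## 2 Gaussian approximation with relative error

We begin with a class of test functions whose derivatives are controlled by their own values.

**Definition 1 (Relative smoothness).** The class $\mathcal F(\beta)$ consists of the smooth functions $F:\mathbb R^p\to(0,\infty)$ such that $\|D^kF(x)\|_1\le k!\,\beta^kF(x)$ for all $x$ and all $k\ge1$.

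**Lemma 1 (Closure properties).** *The class $\mathcal F(\beta)$ contains the positive constants and the functions $e^{\pm\beta x_j}$. It is closed under sums and positive multiples. If $F\in\mathcal F(\beta)$, $F'\in\mathcal F(\beta')$ and $|s|\ge1$, then $FF'\in\mathcal F(\beta+\beta')$ and $F^s\in\mathcal F(2|s|\beta)$.*

Sums do not increase $\beta$, however many terms they contain. This is why the next bound is useful when $p\gg n$.

**Lemma 2 (Relative error).** *Let $\xi_1,\dots,\xi_n$ be i.i.d. and centered, with $\max_j\mathbb E|\xi_{1j}|^3\le b$ and $\|\xi_1\|_\infty\le B$. Let $Z=\mu+n^{-1/2}\sum_i\xi_i$ and $G\sim N(\mu,\Sigma)$. If $F\in\mathcal F(\beta)$ and $4\beta B\le\sqrt n$, then*
$$
\left|\log\frac{\mathbb EF(Z)}{\mathbb EF(G)}\right|\le\Delta:=\frac{70\,b\beta^3}{\sqrt n}+\beta^2\|\operatorname{Cov}(\xi_1)-\Sigma\|_{\max}.
$$

Because the error is relative, it can be summed over any number of possible outputs.

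**Corollary 3 (Randomized summaries).** *In the setting of Lemma 2, suppose a randomized summary of $x$ has density $y\mapsto F_y(x)$, with $F_y\in\mathcal F(\beta)$ for every $y$. Then the laws of the summaries of $Z$ and of $G$ are within total variation distance $\Delta$.*

## 3 Multiple testing with asymptotically linear estimators

### 3.1 The BH procedure

Let $T\in\mathbb R^p$ be a vector of test statistics and $\mu$ the vector of standardized effects. The true nulls are $\mathcal H_0=\{j:\mu_j=0\}$. Put $\mathcal H_1=[p]\setminus\mathcal H_0$ and $\pi_0=|\mathcal H_0|/p$. The p-value of a statistic $z$ is $P(z)=2\bar\Phi(|z|)$ for two-sided tests and $P(z)=\bar\Phi(z)$ for one-sided tests.

For $x\in\mathbb R^p$, define the counts and the null ratio
$$
R_{\mathcal H}(\tau;x)=|\{j\in\mathcal H:P(x_j)\le\tau\}|,\qquad R=R_{[p]},\qquad r(\tau;x)=\frac{R_{\mathcal H_0}(\tau;x)}{p\tau},
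$$
with $r(0;x)=0$. At level $q\in(0,1)$, BH rejects the p-values that are at most
$$
\hat\tau_q(x)=\max\{\tau\in[0,1]:R(\tau;x)\ge p\tau/q\}.
$$
It makes exactly $p\hat\tau_q/q$ rejections. Hence $\hat\tau_q$ is nondecreasing in $q$, and strictly increasing where it is positive. The false discovery and true positive proportions are
$$
\mathrm{FDP}_q(x)=q\,r(\hat\tau_q(x);x),\qquad \mathrm{TPP}_q(x)=\frac{R_{\mathcal H_1}(\hat\tau_q(x);x)}{|\mathcal H_1|\vee1}.
$$
We write $\mathrm{FDR}_q(T)=\mathbb E\,\mathrm{FDP}_q(T)$.

**Assumption 1 (Linear expansion).** There are $c\in(0,1/2)$, $b\ge1$ and $L\ge\log(pn)$ with $b^2L^3\le n^{1-2c}$, and i.i.d. centered vectors $\xi_1,\dots,\xi_n$, such that:

1. Moments: $\max_j\mathbb E|\xi_{1j}|^3\le b$ and $\|\xi_1\|_\infty\le bL$.
2. Covariance: $\|\operatorname{Cov}(\xi_1)-\Sigma\|_{\max}\le n^{-c}/L$ for a correlation matrix $\Sigma$.
3. Remainder: with probability at least $1-\delta$, the vector $Z=\mu+n^{-1/2}\sum_i\xi_i$ satisfies $|T_j-Z_j|\le n^{-c}(\sqrt L+|Z_j|)/L$ for all $j$.

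Neither $\mu$ nor $\Sigma$ is restricted. The term $|Z_j|$ in the remainder allows studentization when effects are large.

### 3.2 Doubly robust estimators

Let $\theta_j$ be the standardized or quantile treatment effect on outcome $j$, and let $L=\log(pn)$. Under their boundedness and nuisance conditions, the estimators of Du et al. (2024, Section 4) satisfy
$$
\begin{aligned}
\max_j\Big|\hat\theta_j-\theta_j-\frac1n\sum_{i}\varphi_{ij}\Big|&=O_{\mathbb P}\big(\varrho_n+\delta_m+\vartheta\sqrt{L/n}+L/n\big),\\
\max_j|\hat\sigma_j^2-\sigma_j^2|&=O_{\mathbb P}\big(\vartheta+\sqrt{L/n}\big).
\end{aligned}\tag{1}
$$
Here the influence functions $\varphi_{ij}$ are centered and uniformly bounded, with variances $\sigma_j^2$. The rate $\vartheta$ is the first-order nuisance error and $\varrho_n$ is the second-order one. The term $\delta_m$ is the bias of outcomes derived from $m$ cells.

**Proposition 4 (Doubly robust statistics).** *Suppose (1) holds, $\min_j\sigma_j$ is bounded away from zero, and for some $c\in(0,1/4)$,*
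$$
\max\big\{L^{3/2}/\sqrt n,\ L\vartheta,\ \sqrt{nL}\,(\varrho_n+\delta_m)\big\}=O(n^{-2c}).
$$
*Then for large $n$, the statistics $T_j=\sqrt n\,\hat\theta_j/\hat\sigma_j$ satisfy Assumption 1 with $\mu_j=\sqrt n\,\theta_j/\sigma_j$, $\xi_{ij}=\varphi_{ij}/\sigma_j$, $\Sigma=\operatorname{Cov}(\xi_1)$ and $\delta\to0$.*

The dimension enters through $L^3/n$. The approximation of the maximum in Du et al. (2024) requires $L^7/n\to0$ and pairwise correlations bounded away from one.

## 4 Universality of false discoveries

### 4.1 Coupling with a Gaussian vector

We say that the tests are *regular* if they are two-sided, or if they are one-sided and $\Sigma_{jk}\ge0$ for all $j,k\in\mathcal H_0$. Our main result is the following.

**Theorem 5 (Universality of BH).** *Suppose Assumption 1 holds and $n\ge n_0(c)$. Let $\varepsilon=n^{-c/400}$. Then $T$ and $G\sim N(\mu,\Sigma)$ can be coupled so that, with probability at least $1-\delta-\varepsilon$, the following hold simultaneously.*

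*(a) Cutoff: for all $q\in(\varepsilon,1-\varepsilon)$,*
$$
\hat\tau_{q-\varepsilon}(G)\le\hat\tau_q(T)\le\hat\tau_{q+\varepsilon}(G).
$$

*(b) Power: for all $q\in(\varepsilon,1-\varepsilon)$,*
$$
\mathrm{TPP}_{q-\varepsilon}(G)-\varepsilon\le\mathrm{TPP}_q(T)\le\mathrm{TPP}_{q+\varepsilon}(G)+\varepsilon.
$$

*(c) False discoveries: if the tests are regular, then*
$$
|\mathrm{FDP}_q(T)-\mathrm{FDP}_q(G)|\le\varepsilon
$$
*for all $q\in(0,1)$ outside a random set of Lebesgue measure at most $\varepsilon$.*

The theorem is uniform in $\mu$ and $\Sigma$. It needs no sparsity, no minimum signal strength and no lower bound on the number of discoveries.

It also justifies the Gaussian multiplier bootstrap. The matrix $\Sigma$ may be any realized estimate $\hat\Sigma$ within $n^{-c}/L$ of $\operatorname{Cov}(\xi_1)$. Simulating from $N(\mu,\hat\Sigma)$ then reproduces the behavior of BH on $Z$, for every hypothesized $\mu$.

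Part (c) does not follow from part (a). The cutoff can cross about $\log p$ orders of magnitude as $q$ varies, and the null ratio could in principle oscillate on each of them. The next theorem shows that it changes only of order $(\log\log p)^2$ times, at any fixed resolution.

**Theorem 6 (Oscillations of Gaussian exceedance counts).** *Let $G\sim N(\mu,\Sigma)$ for a correlation matrix $\Sigma$, and suppose the tests are regular. Let $\gamma\in(0,1)$ and $\Lambda\ge3$. With probability at least $1-\gamma$, there is a set of at most $C\gamma^{-14}\log^2(\Lambda/\gamma)$ cut points with the following property. On every subinterval of $[e^{-\Lambda},1]$ that contains no cut point, $r(\cdot\,;G)$ varies by at most $\gamma$.*

For independent nulls the ratio is a martingale, and such bounds are classical (Lépingle, 1976). Under general correlation it is not a martingale. Wei (2026) bounds its size, and Theorem 6 bounds its fluctuations.

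At the price of a smaller range of $p$, the same method couples the counts at all thresholds. These counts determine the error and power of any thresholding rule.

**Proposition 7 (All thresholds).** *In the setting of Theorem 5, suppose also that $L\le n^{c/18}$. There is a coupling under which, with probability at least $1-\delta-\varepsilon$,*
$$
R_{\mathcal H}(\tau;T)\le(1+\varepsilon)R_{\mathcal H}\big((1+\varepsilon)\tau;G\big)
$$
*for all $\tau\ge1/(pn)$ and $\mathcal H\in\{\mathcal H_0,\mathcal H_1\}$, and the same holds with $T$ and $G$ exchanged.*

### 4.2 Sharpness

**Proposition 8 (Limits of universality).** *Consider two-sided tests with $T=Z$, bounded summands and $\Sigma=\operatorname{Cov}(\xi_1)$.*

*(a) Dimension: if $n^{1/3}\ll\log p\ll n^{1/2}$, there are models with independent coordinates in which $\mathrm{FDR}_q(T)\to1$ and $\mathrm{FDR}_q(G)=q$ for every $q\in(0,1)$.*

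*(b) Exceptional levels: for each $q\in(0,0.3]$, there are models with $p\asymp\sqrt n$ that satisfy Assumption 1 with $\delta=0$, and in which, along even $n$,*
$$
\liminf\{\mathrm{FDR}_q(T)-\mathrm{FDR}_q(G)\}>0 .
$$

Part (a) is the skewness effect that Liu and Shao (2014) identified for t-statistics. Part (b) is of a different kind. Each statistic is a shifted sum of random signs and $p$ is smaller than $n$. Nevertheless, the Gaussian calculation understates the FDR at a prescribed level such as $0.05$.

## 5 Simultaneous inference

Throughout this section, the conditions of Theorem 5 hold. Let $W_1$ denote the Wasserstein distance between laws.

**Corollary 9 (Transfer of error rates).** *For regular tests,*
$$
\int_0^1W_1\big(\mathrm{FDP}_q(T),\mathrm{FDP}_q(G)\big)\,dq\le3\varepsilon+\delta .
$$
*In particular, the same bound holds for $\int_0^1|\mathrm{FDR}_q(T)-\mathrm{FDR}_q(G)|\,dq$.*

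Thus BH fails on an interval of levels only if it fails for the Gaussian vector, and conversely, up to a vanishing error. A small randomization of the level turns this into a guarantee at a prescribed level.

**Corollary 10 (Positive correlation).** *Suppose the tests are one-sided, $\mu\ge0$ and $\Sigma\ge0$ entrywise. Let $0<d<q<1$. If BH is run at an independent level drawn uniformly from $[q-d,q]$, its FDR is at most $\pi_0q+(3\varepsilon+\delta)/d$.*

The next bound holds at every level and needs no randomization.

**Corollary 11 (Arbitrary correlation).** *For two-sided tests and all $q,x\in(0,1)$,*
$$
\mathbb P\{\mathrm{FDP}_q(T)\ge x\}\le e\pi_0q/x+10\varepsilon+\delta .
$$

Hence BH at level $x\alpha/e$ asymptotically keeps $\mathbb P(\mathrm{FDP}\ge x)$ below $\alpha$. This is the error criterion of Du et al. (2024), attained here at a level that does not depend on $p$. By Proposition 4, these corollaries apply to their estimators.

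## 6 Discussion

This paper shows that the Gaussian model describes BH for asymptotically linear statistics under arbitrary dependence, up to the optimal exponent of $\log p$. The model can therefore be used both to study the procedure and to simulate it.

Several limitations remain. The rate $\varepsilon$ is slow and has not been optimized, so the theorem does not certify accuracy at current sample sizes. Part (c) does not cover one-sided tests with negatively correlated nulls. We do not know the optimal range of $p$ in Proposition 7. Finally, universality does not make BH valid at its nominal level, since the Gaussian counterexamples are part of the limiting model.

---

# Supplementary material

## A Related work

Gaussian approximation for maxima with $p\gg n$ is due to Chernozhukov et al. (2013). Recent work sharpens the rates under general covariance (Gao and Zhang, 2026; Lopes and Masini, 2026), treats the $k$th largest coordinate (Song and Feng, 2026), and gives relative errors for tails of maxima (Wu et al., 2026). These results do not cover a ratio of counts at a random cutoff.

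For the FDP under strong dependence, Efron (2007), Fan et al. (2012) and Fithian and Lei (2022) work with Gaussian statistics or an otherwise known dependence model. Davenport et al. (2022) justify bootstrap FDP bounds for a fixed number of hypotheses. Liu and Shao (2014) allow non-Gaussian data and exponential dimension under weak dependence.

Our proofs borrow several ideas. Lemma 2 is a multiplicative form of Lindeberg's replacement method (see Chatterjee, 2006). The noisy cutoff in Appendix D is inspired by threshold mechanisms in differential privacy (see Dwork et al., 2021). The integrated count, its monotonicity and its maximal inequality in Appendix C are due to Wei (2026). The dyadic step there is the Rademacher–Menshov argument.

## B Proofs for Sections 2 and 3

### B.1 Proof of Lemma 1

The claims on constants, exponentials and sums are immediate. Leibniz's rule gives
$$
\|D^k(FF')\|_1\le k!\sum_{l=0}^k\beta^l\beta'^{\,k-l}FF'\le k!(\beta+\beta')^kFF'.
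$$
For powers, apply Faà di Bruno's formula. We have $|s(s-1)\cdots(s-l+1)|\le l!\,|s|^l$. The sum of $l!\prod_B|B|!$ over the partitions of $[k]$ into $l$ blocks $B$ equals $k!\binom{k-1}{l-1}$. Hence
$$
\|D^kF^s\|_1\le k!\,\beta^kF^s\sum_{l=1}^k\binom{k-1}{l-1}|s|^l\le k!\,(2|s|\beta)^kF^s.\qquad\square
$$

### B.2 Proofs of Lemma 2 and Corollary 3

The first derivative bound gives $|\log F(x+y)-\log F(x)|\le\beta\|y\|_\infty$. The higher bounds show that the Taylor series of $F(x+y)$ at $x$ converges to it when $\beta\|y\|_\infty\le1/2$.

**Part (1) Doubling the sample size.** For $N\ge n$, put $Y=\xi_1/\sqrt N$ and $Y'=(\xi_1+\xi_2)/\sqrt{2N}$. They have the same mean and covariance. Each has supremum norm at most $1/(2\beta)$ and coordinatewise third absolute moments at most $3bN^{-3/2}$.

By Hölder's inequality, every mixed moment of order $k\ge3$ is at most $3bN^{-3/2}(2\beta)^{3-k}$ in absolute value. The Taylor terms of order at least three therefore contribute at most $6b\beta^3N^{-3/2}F(x)$ to each of $\mathbb EF(x+Y)$ and $\mathbb EF(x+Y')$. Both expectations are at least $e^{-1/2}F(x)$. So each is at most $1+20b\beta^3N^{-3/2}$ times the other, for every $x$.

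Let $Z_N=\mu+N^{-1/2}\sum_{i\le N}\xi_i$. Replacing the $N$ summands one at a time gives
$$
|\log\mathbb EF(Z_N)-\log\mathbb EF(Z_{2N})|\le20b\beta^3N^{-1/2}.
$$
Summing over $N=n,2n,4n,\dots$ gives at most $70b\beta^3/\sqrt n$. With $p$ fixed, $\mathbb EF(Z_N)\to\mathbb EF(G_0)$ for $G_0\sim N(\mu,\operatorname{Cov}\xi_1)$. This follows from the central limit theorem, since $F$ grows at most exponentially and the $Z_N$ are uniformly sub-Gaussian.

**Part (2) Changing the covariance.** Let $G_t\sim N(\mu,(1-t)\operatorname{Cov}\xi_1+t\Sigma)$. Gaussian integration by parts gives
$$
\Big|\frac d{dt}\mathbb EF(G_t)\Big|\le\frac12\|\operatorname{Cov}\xi_1-\Sigma\|_{\max}\,\mathbb E\|D^2F(G_t)\|_1\le\beta^2\|\operatorname{Cov}\xi_1-\Sigma\|_{\max}\,\mathbb EF(G_t).
$$
Integrating the logarithmic derivative proves Lemma 2.

In Corollary 3, the two summaries have densities satisfying $\mathbb EF_y(Z)\ge e^{-\Delta}\mathbb EF_y(G)$. Their distance is thus at most $1-e^{-\Delta}\le\Delta$. $\square$

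### B.3 Proof of Proposition 4

Let $e_j=\hat\theta_j-\theta_j-n^{-1}\sum_i\varphi_{ij}$. Then $T_j=(\sigma_j/\hat\sigma_j)(Z_j+\sqrt n\,e_j/\sigma_j)$. By (1) and the rate condition,
$$
\max_j|\sigma_j/\hat\sigma_j-1|=O_{\mathbb P}(n^{-2c}/L),\qquad \sqrt n\max_j|e_j|=O_{\mathbb P}(n^{-2c}/\sqrt L).
$$
This gives condition 3 with $\delta\to0$. The other conditions hold with constant $b$. $\square$

## C Proof of Theorem 6

For $j\in\mathcal H_0$, the variable $Y_j=-\log P(G_j)$ is standard exponential. For $y\ge0$, define
$$
g(y)=\frac1p\sum_{j\in\mathcal H_0}(Y_j-y)_+,\qquad H(y)=e^yg(y).
$$
Then $\mathbb EH(y)=\pi_0\le1$ for all $y$.

**Part (1) Monotonicity.** Let $E=\{\max_{y\in\mathcal Y}H(y)\le u\}$ for a finite set $\mathcal Y$. We claim that
$$
y\mapsto\mathbb E[H(y)\mathbf 1_E]\quad\text{is nonincreasing.}\tag{2}
$$
Write the null subvector as $G^\perp+G_j\Sigma_{\cdot j}$, where $G^\perp$ is centered Gaussian and independent of $G_j$.

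For two-sided tests, $-\log P$ is even and convex, so $E$ is a symmetric convex set. By Anderson's (1955) inequality, $\mathbb P(E\mid G_j=z)$ is even in $z$ and nonincreasing in $|z|$. For regular one-sided tests, $E$ is a decreasing set and $\Sigma_{\cdot j}\ge0$, so this probability is nonincreasing in $z$.

In both cases $k_j(v)=\mathbb P(E\mid Y_j=v)$ is nonincreasing. The claim follows from
$$
\mathbb E[e^y(Y_j-y)_+\mathbf 1_E]=\int_0^\infty se^{-s}k_j(y+s)\,ds .
$$

**Part (2) Size and squared increments.** Put $A=2/\gamma$ and $h=c_0\gamma^2$, where $c_0$ is a small absolute constant. Let $2^d$ be the smallest power of two exceeding $\Lambda/h$. Write $y_l=lh$ and $H_l=H(y_l)$ for $0\le l\le2^d$, and let $\Omega=\{\max_lH_l\le A\}$.

Let $\sigma$ be the first index with $H_l>A$, or $2^d$ if there is none. By (2),
$$
A\,\mathbb P(\Omega^c)\le\mathbb EH_\sigma=\mathbb EH_0+\sum_{l<2^d}\mathbb E[(H_{l+1}-H_l)\mathbf 1\{\sigma>l\}]\le1 .
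$$

Next let $f(x)=\int_0^A(x-u)_+\,du$, so that $f'(x)=\int_0^A\mathbf 1\{x>u\}\,du$. For $l<l'$, (2) and $\mathbb EH_l=\mathbb EH_{l'}$ give $\mathbb E[f'(H_l)(H_{l'}-H_l)]\ge0$. The function $f$ is convex, and it equals $x^2/2$ on $[0,A]$. Therefore
$$
\tfrac12\,\mathbb E[(H_{l'}-H_l)^2\mathbf 1_\Omega]\le\mathbb Ef(H_{l'})-\mathbb Ef(H_l).
$$
The right side telescopes, and $0\le\mathbb Ef(H_l)\le A$. So along any fixed partition, the squared increments on $\Omega$ have expected sum at most $2A$.

**Part (3) Random partitions.** Let $V$ be the largest sum of squared increments of $(H_l)$ over all partitions. Each index interval is a union of at most $2(d+1)$ dyadic intervals, and nonoverlapping intervals use different ones. Apply the Cauchy–Schwarz inequality, and then Part (2) to each of the $d+1$ dyadic partitions. This gives $\mathbb E[V\mathbf 1_\Omega]\le4A(d+1)^2$.

With probability at least $1-\gamma$, therefore, $\Omega$ holds and $V\le8A(d+1)^2/\gamma$. We work on this event.

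Split the indices into consecutive blocks. Start a new block whenever $H_l$ differs from the first value of the current block by more than $h^2$. The number of blocks is at most $1+V/h^4\le C\gamma^{-10}d^2$.

**Part (4) From $H$ to $r$.** The nonincreasing function $e^{-y}r(e^{-y})$ equals $-g'(y)$ almost everywhere. Thus, for $y\in[y_l,y_{l+1}]$,
$$
\frac{g(y_{l+1})-g(y_{l+2})}h\le e^{-y}r(e^{-y})\le\frac{g(y_{l-1})-g(y_l)}h,\tag{3}
$$
where the upper bound requires $l\ge1$.

Call the cell $[y_l,y_{l+1}]$ interior if $l-1,\dots,l+2$ lie in one block. If $u\le A$ is the first value of that block, (3) gives $|r(e^{-y})-u|\le CAh$ on the cell. For small $c_0$, this is at most $\gamma/2$. So $r$ varies by at most $\gamma$ along any run of interior cells.

There are at most three other cells per block. On each of them $r\le CA/h$, by (3), or by $r\le e^h$ on the first cell. There $r(e^{-y})$ is $e^{y-y_l}$ times a nonincreasing function, so its total variation is at most $CA/h$. Such a cell can be cut at $CA/(h\gamma)\le C\gamma^{-4}$ points, including its endpoints, into open pieces of oscillation at most $\gamma$.

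In total there are at most $C\gamma^{-14}d^2$ cut points, and $d\le C\log(\Lambda/\gamma)$. $\square$

## D Proofs of Theorem 5 and Proposition 7

### D.1 Proof of Theorem 5

Set
$$
\eta=n^{-c/20},\quad a=\eta^{-2},\quad\omega=e^{-a\eta},\quad\lambda=4a\sqrt L,\quad K=\lceil2L/\eta\rceil,
$$
and let $\tau_k=e^{-k\eta}$, with $\tau_\infty=0$. Since $L\le n^{1/3}$, we have $K\le n$ for large $n$. The number $\omega$ is smaller than any fixed power of $1/n$.

**Step (1) Soft counts.** For $1\le k\le K+1$, let $t_k$ solve $P(t_k)=\tau_k$, with $t_k>0$ in the two-sided case. Then $|t_k|\le3\sqrt L$. The normal hazard rate is at most $4\sqrt L$ on this range, so $t_k-t_{k-1}\ge\eta/(4\sqrt L)$ for $k\ge2$. Put
$$
\chi(z)=\begin{cases}e^{\lambda z}+e^{-\lambda z}&\text{(two-sided)},\\ e^{\lambda z}+e^{-3\lambda\sqrt L}&\text{(one-sided)},\end{cases}
\qquad\psi_k(z)=\frac{\chi(z)}{\chi(z)+\chi(t_k)},\qquad\psi_0=1 .
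$$
The function $\chi$ increases as the p-value decreases, and $\chi(t_{k-1})\le2\omega\chi(t_k)$ for $k\ge2$. It follows that
$$
\mathbf 1\{P(z)\le\tau_{k+1}\}\le(1+2\omega)\psi_k(z),\qquad
\psi_k(z)\le\mathbf 1\{P(z)\le\tau_{k-1}\}+4\omega\psi_{k-1}(z).\tag{4}
$$
The first inequality holds for $0\le k\le K$ and the second for $1\le k\le K$. For the first, $P(z)\le\tau_{k+1}$ gives $\chi(t_k)/\chi(z)\le2\omega$ when $k\ge1$. For the second, $P(z)>\tau_{k-1}$ gives $\psi_k\le2\omega\chi(z)/\chi(t_{k-1})$ and $\psi_{k-1}\ge\chi(z)/\{2\chi(t_{k-1})\}$.

Let $N_k(x)$, $N_k^0(x)$ and $N_k^1(x)$ be the sums of $\psi_k(x_j)$ over $[p]$, $\mathcal H_0$ and $\mathcal H_1$. By Lemma 1, the nonempty sums belong to $\mathcal F(4\lambda)$.

These counts are insensitive to the remainder in Assumption 1. Indeed, $(\log\psi_k)'=(1-\psi_k)\chi'/\chi$, so
$$
|(\log\psi_k)'(z)|\le\lambda\min\{1,2e^{-\lambda(|z|-3\sqrt L)}\}.
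$$
Suppose the event in condition 3 holds. If $|Z_j|\le10\sqrt L$, then $\log\psi_k$ changes by at most $44an^{-c}$ between $Z_j$ and $T_j$. Otherwise the segment between them stays at distance at least $|Z_j|/2$ from zero. The change is then at most $4\lambda|Z_j|e^{-\lambda|Z_j|/5}n^{-c}$. In both cases,
$$
|\log\psi_k(T_j)-\log\psi_k(Z_j)|\le Can^{-c}.\tag{5}
$$

**Step (2) A noisy cutoff.** Fix $q\in[10\eta,1-10\eta]$. Put $v_k=qN_k/(p\tau_k)$ and $U_k=\sum_{l=0}^kv_l^a$, with $U_{-1}=0$. Let $\zeta>0$ be an independent variable with $\mathbb P(\zeta>u)=1/(1+u)$. Define $\kappa=\min\{0\le k\le K:U_k\ge\zeta\}$, with $\kappa=\infty$ if there is no such $k$. Given $x$,
$$
\mathbb P(\kappa=k)=\frac{v_k^a}{(1+U_{k-1})(1+U_k)},\qquad\mathbb P(\kappa=\infty)=\frac1{1+U_K}.\tag{6}
$$
We claim that, whenever $\omega\le\zeta\le1/\omega$,
$$
\kappa\ge1,\qquad v_k\le e^\eta\ \text{ for }k<\kappa,\qquad\hat\tau_{q-5\eta}\le\tau_{\kappa+1},\qquad\tau_{\kappa-1}\le\hat\tau_{q+5\eta}.\tag{7}
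$$
The first claim holds because $v_0=q<e^{-2\eta}$. The second holds because $v_k^a<\zeta\le e^{a\eta}$ for $k<\kappa$.

For the third, let $q'=qe^{-4\eta}\ge q-5\eta$, and suppose $\hat\tau_{q'}>0$. Then $e^{-L}\le\hat\tau_{q'}\le\tau_1$, so $\tau_{l+2}<\hat\tau_{q'}\le\tau_{l+1}$ for some $0\le l\le K$. By (4),
$$
v_l\ge\frac{qR(\hat\tau_{q'})}{(1+2\omega)p\tau_l}=\frac{e^{4\eta}\hat\tau_{q'}}{(1+2\omega)\tau_l}>e^\eta .
$$
Hence $\kappa\le l$, and $\hat\tau_{q'}\le\tau_{\kappa+1}$.

For the fourth, suppose $\kappa<\infty$. Some $l\le\kappa$ has $v_l^a\ge\omega/(K+1)\ge\omega^2$, that is, $v_l\ge e^{-2\eta}$. The first such $l$ is positive. By (4),
$$
\frac{qR(\tau_{l-1})}{p\tau_l}\ge v_l-4\omega e^\eta v_{l-1}\ge e^{-3\eta}.
$$
Thus $\hat\tau_{qe^{4\eta}}\ge\tau_{l-1}\ge\tau_{\kappa-1}$. Since $qe^{4\eta}\le q+5\eta$, this proves (7).

**Step (3) The coupling.** Let $q_i=10\eta i$ for $1\le i\le J=\lfloor1/(10\eta)\rfloor-1$. We build a randomized summary of $x$, using a fresh copy of $\zeta$ for each entry.

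First record the indices $\kappa_1,\dots,\kappa_J$ of Step (2) at the levels $q_i$. Then record $\zeta F$ for each of the functions
$$
F=(N^1_{\kappa_i})^a,\qquad F=\sum_{k\in\mathcal K_i}\tilde r_k^{\,a},\qquad F=\sum_{k\in\mathcal K_i}\tilde r_k^{\,-a},
$$
where $\tilde r_k=N_k^0/(p\tau_k)$ and $\mathcal K_i=\{\kappa_{i+2},\dots,\kappa_i\}$. We take $F=1$ whenever an index is infinite or undefined, or a sum is empty.

Given $x$ and the indices, $\zeta F$ has density $y\mapsto F/(F+y)^2$. By Lemma 1, this density and the probabilities in (6) belong to $\mathcal F(40a\lambda)$ as functions of $x$. The density of the whole summary is a product of at most $1/\eta$ such factors. It therefore lies in $\mathcal F(\beta)$ with $\beta=160\eta^{-5}\sqrt L$.

Assumption 1 gives $bL^{3/2}/\sqrt n\le n^{-c}$, so $4\beta bL\le\sqrt n$. By Corollary 3, the summaries of $Z$ and $G$ are within total variation distance $C\eta^{-15}n^{-c}=C\eta^5$.

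On the event in condition 3, (5) shows that replacing $Z$ by $T$ changes each log factor by at most $Ca^2n^{-c}$. The total change is at most $C\eta^{-5}n^{-c}$. Hence the summaries of $T$ and $G$ are within distance $\delta+C\eta^5$.

Couple the two summaries maximally. Then draw $T$ and $G$, with their noise variables, from their conditional laws given their summaries. With probability at least $1-\delta-C\eta^5$, the summaries coincide and all noise variables lie in $[\omega,1/\omega]$. We work on this event.

The vectors $T$ and $G$ now share the indices $\kappa_i$, and both satisfy (7). Each recorded $F$ has $F(T)/F(G)\in[\omega^2,\omega^{-2}]$. Taking $a$th roots and using $K+1\le1/\omega$, we obtain:

- $N^1_{\kappa_i}(T)$ and $N^1_{\kappa_i}(G)$ agree within a factor $e^{2\eta}$;
- the values of $\max_{\mathcal K_i}\tilde r_k$ at $T$ and at $G$ agree within a factor $e^{3\eta}$, and so do the values of $\min_{\mathcal K_i}\tilde r_k$.

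Also, (7) gives $\tau_{\kappa_i-1}\le\tau_{\kappa_{i+1}+1}$, so the $\kappa_i$ are nonincreasing in $i$.

**Step (4) Cutoff and power.** The intervals $\mathcal Q_i=[q_i+5\eta,q_i+15\eta]$, $1\le i\le J-2$, cover $[15\eta,1-25\eta]$. For $q\in\mathcal Q_i$ and $x\in\{T,G\}$, (7) gives
$$
\hat\tau_{q-20\eta}(G)\le\tau_{\kappa_i+1}\le\tau_{\kappa_i-1}\le\hat\tau_q(x)\le\tau_{\kappa_{i+2}+1}\le\tau_{\kappa_{i+2}-1}\le\hat\tau_{q+20\eta}(G).\tag{8}
$$
This proves (a).

For (b), we may assume that $p_1=|\mathcal H_1|>0$ and $k=\kappa_{i+2}<\infty$, since otherwise $\mathrm{TPP}_q(T)=0$. By (4) and (8),
$$
\mathrm{TPP}_q(T)\le\frac{(1+2\omega)N^1_k(T)}{p_1}\le\frac{e^{3\eta}N_k^1(G)}{p_1}\le e^{3\eta}\{\mathrm{TPP}_{q+20\eta}(G)+4\omega\}.
$$
The argument is symmetric in $T$ and $G$, so (b) follows.

**Step (5) False discoveries.** Assume $\mathcal H_0\ne\varnothing$, as otherwise both proportions vanish. Apply Theorem 6 to $G$ with $\gamma=\eta^{1/16}$ and $\Lambda=3L$. At a further cost $\gamma$ in probability, there are at most $C\gamma^{-14}\log^2n$ cut points.

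If $\kappa_{i+2}=\infty$, both proportions vanish on $\mathcal Q_i$ by (8). At most two indices $i$ have $\kappa_{i+2}<\infty=\kappa_i$, and we discard them. For each remaining $i$, let
$$
\mathcal I_i=[\tau_{\kappa_i+1},\tau_{\kappa_{i+2}-1}]\subseteq[e^{-\Lambda},1].
$$
By (7), $\mathcal I_i\subseteq[\hat\tau_{q_i-5\eta}(G),\hat\tau_{q_i+25\eta}(G)]$. Since positive cutoffs increase strictly with the level, a point belongs to at most four of the $\mathcal I_i$.

Discard every $i$ for which $\mathcal I_i$ contains a cut point. Together with the two ends of $(0,1)$, the discarded levels have measure at most $C\eta\gamma^{-14}\log^2n\le\gamma$.

Fix a retained $i$ and $q\in\mathcal Q_i$. For $k\in\mathcal K_i$, (7) gives $N_{k-1}\le e^\eta p\tau_{k-1}/q_i$. Combining this with (4), we find for both $T$ and $G$ that
$$
\begin{aligned}
r(\tau)&\le e^{3\eta}\tilde r_k&&\text{for }\tau\in[\tau_{k+2},\tau_{k+1}],\\
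\tilde r_k&\le e^{2\eta}r(\tau)+\eta&&\text{for }\tau\in[\tau_{k-1},\tau_{k-2}].
\end{aligned}\tag{9}
$$
The interval $\mathcal I_i$ contains $\hat\tau_q(G)$ and both $\tau_{k-1}$ and $\tau_{k+1}$. On it, $r(\cdot\,;G)$ varies by at most $\gamma$. Since $q\,r(\hat\tau_q(G);G)=\mathrm{FDP}_q(G)\le1$, (9) yields
$$
|q\,\tilde r_k(G)-\mathrm{FDP}_q(G)|\le C\gamma\qquad\text{for all }k\in\mathcal K_i .
$$
The maxima and minima over $\mathcal K_i$ were coupled in Step (3). So the same bound holds with $\tilde r_k(T)$ in place of $\tilde r_k(G)$.

By (8), $\hat\tau_q(T)$ lies in an interval of each of the two types in (9), for suitable indices in $\mathcal K_i$. Applying (9) to $T$ gives $|\mathrm{FDP}_q(T)-\mathrm{FDP}_q(G)|\le C\gamma$. Finally, $C\gamma=Cn^{-c/320}\le\varepsilon$ for large $n$. $\square$

### D.2 Proof of Proposition 7

Repeat Step (1) with $a=2L/\eta$, so that $\omega=e^{-2L}$. The bounds (4) and (5) remain valid. Record $\zeta(1+N_k^s)^a$ for $1\le k\le K$ and $s\in\{0,1\}$, with independent copies of $\zeta$.

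The density of this summary lies in $\mathcal F(\beta)$ with $\beta=CKa\lambda\le CL^{7/2}\eta^{-3}$. As in Step (3), the summaries of $T$ and $G$ are within distance $\delta+CL^9\eta^{-9}n^{-c}\le\delta+C\eta$. Couple them as before. With probability at least $1-\delta-C\eta$, every $1+N_k^s$ then agrees for $T$ and $G$ within a factor $e^{2\eta}$.

If $\tau>\tau_2$, the claim is trivial because $(1+\varepsilon)\tau\ge1$. Otherwise choose $k$ with $\tau_{k+2}<\tau\le\tau_{k+1}$. By (4) and $\omega p\le1/n$,
$$
1+R_{\mathcal H}(\tau;T)\le e^{3\eta}\{1+R_{\mathcal H}(e^{3\eta}\tau;G)\}.
$$
The counts are integers, so this implies the claim. The argument is symmetric in $T$ and $G$. $\square$

## E Sharpness and error control

### E.1 Proof of Proposition 8

**Part (a).** Take $\mu=0$ and independent standardized Bernoulli coordinates with skewness $s>0$. Let $t$ solve $2\bar\Phi(t)=q/p$, so that $n^{1/6}\ll t\ll n^{1/4}$. Cramér's theorem (Petrov, 1975, Chapter VIII) gives
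$$
\mathbb P(T_1>t)/\bar\Phi(t)\sim\exp\{st^3/(6\sqrt n)\}\to\infty .
$$
Hence some p-value is below $q/p$ with probability tending to one, and $\mathrm{FDR}_q(T)\to1$. For independent uniform p-values, the FDR equals $q$.

**Part (b).** Here constants may depend on $q$. The idea is to make the count of p-values tangent to the BH boundary. A lattice variable then touches the boundary, while a continuous one does not.

*Construction.* Define $z$, $t_0$ and $v$ by
$$
2\bar\Phi(z)=q,\qquad\bar\Phi(t_0)=q/3,\qquad v=\bar\Phi(t_0)/\phi(t_0).
$$
Then $v<1<z<t_0$. Let $h=2/\sqrt n$, $M=\lfloor v/h\rfloor$, $p=3M$ and $\ell(t)=2p\bar\Phi(t)/q$. Define $t_*$ by $\ell(t_*)=2M+1$. Since $\ell(t_0)=2M$, we have $t_*=t_0-O(1/M)$.

Let $w_1<\dots<w_M$ be the first $M$ points of $h\mathbb Z$ strictly above $t_*$. Let $x(w)$ have $M$ coordinates equal to $w$, which are the nulls, and the $2M$ non-null coordinates $t_*\pm(w-w_l)$. Put $T=x(W_n)$, where $W_n\in h\mathbb Z$ is a normalized sum of $n$ independent random signs. Then $G=x(W)$ with $W\sim N(0,1)$.

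Let $N(t)=|\{j:|x_j(w)|\ge t\}|$. BH rejects the coordinates with $|x_j|\ge\hat t$, where $\hat t$ is the first $t\ge z$ with $N(t)\ge\ell(t)$. It makes $\ell(\hat t)$ rejections.

We have $\ell'(t_*)=-2/h+O(1)$, and $\ell''\ge M/C$ on $[z,t_0+1]$. On that interval, therefore,
$$
\ell(t_*+u)\ge2M+1-2u/h+Mu^2/C-C/M.\tag{10}
$$
For $0<w\le2t_*+z$, all coordinates exceed $-z$. For $t_*+u\ge z$, the non-null part of $N(t_*+u)$ is then
$$
\begin{cases}M+|\{l:|w-w_l|\le-u\}|,&u\le0,\\ M-|\{l:|w-w_l|<u\}|,&u>0.\end{cases}\tag{11}
$$
In particular, $N(t_*+u)\le2M+1-2u/h$ for $u\le0$. By (10), $\hat t\ge t_*-C/\sqrt M$ for such $w$.

*Outside the window $[t_0,t_0+v]$.* Fix a small $\epsilon>0$. For large $n$:

- If $w\le0$, the nulls have the smallest absolute value, so the FDP is $\frac13\mathbf 1\{|w|\ge z\}$.
- If $0<w<t_0-\epsilon$, the FDP is zero.
- If $t_0+v+\epsilon<w\le2t_*+z$, then $N(t_0)=2M=\ell(t_0)$. So $\hat t\to t_0$, and the FDP tends to $1/2$ uniformly.
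- If $w>2t_*+z$, every $|x_j(w)|$ increases with $w$ and the nulls stay rejected. So the FDP is monotone in $w$.

The Kolmogorov distance between $W_n$ and $W$ tends to zero. Letting $\epsilon\downarrow0$, we see that the region outside the window contributes $o(1)$ to $\mathrm{FDR}_q(T)-\mathrm{FDR}_q(G)$.

*Inside the window.* Let $\pi_->\pi_+$ be the normal probabilities of the lower and upper halves of the window.

If $w=w_l$ for some $l$, then $N(t_*)=2M+1=\ell(t_*)$, and the FDP tends to $1/2$ uniformly. The window thus contributes $(\pi_-+\pi_+)/2+o(1)$ to $\mathrm{FDR}_q(T)$.

For general $w$, let $d=\operatorname{dist}(w,h\mathbb Z)/h$ and $s(w)=\max(2d,1-2d)$. The number of lattice points in an interval of radius $|u|$ centered at $w$ differs from $2|u|/h$ by at most $s(w)$.

Suppose $t_0+\epsilon<w<t_0+v/2-\epsilon$. For $0<u\le w-t_*$, all lattice points at distance less than $u$ from $w$ are among the $w_l$. So (11) gives
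$$
N(t_*+u)\le2M-2u/h+s(w)\qquad\text{whenever }z\le t_*+u\le w .
$$
By (10), the nulls are not rejected unless $s(w)\ge1-C/M$. This exception has measure $O(1/M)$ within the window. The window therefore contributes at most $\pi_++o(1)$ to $\mathrm{FDR}_q(G)$.

The lower limit of the difference is at least $(\pi_--\pi_+)/2>0$. $\square$

### E.2 Proofs of Corollaries 9–11

On the event of Theorem 5, $\int_0^1|\mathrm{FDP}_q(T)-\mathrm{FDP}_q(G)|\,dq\le2\varepsilon$. Elsewhere the integral is at most one. Taking expectations proves Corollary 9.

For one-sided Gaussian tests with nonnegative correlations, $\mathrm{FDR}_u(G)\le\pi_0u$ at every level $u$ (Benjamini and Yekutieli, 2001, Theorem 1.2 and Section 3.1). Averaging over $u\in[q-d,q]$ and applying Corollary 9 proves Corollary 10.

For Corollary 11, let $u=\pi_0q/x$. We may assume $0<u<1/e$. We use the argument of Su (2018). If $\mathrm{FDP}_q(T)\ge x$, then $\hat\tau_q>0$ and $R_{\mathcal H_0}(\hat\tau_q)\ge|\mathcal H_0|\hat\tau_q/u$. So BH applied to the nulls alone makes a rejection at level $u$, and hence at level $u\vee2\varepsilon$.

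The null subvector satisfies Assumption 1 with the same $L$. By Theorem 5(a), this event has probability at most $\delta+\varepsilon$ plus the probability of a rejection for the Gaussian nulls at level $u+3\varepsilon$. Wei (2026, Corollary 2.2) shows that two-sided BH at level $u'$, applied to any centered Gaussian vector with unit variances, makes a rejection with probability at most $eu'$. The total is at most $eu+10\varepsilon+\delta$. $\square$
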